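\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{beau}{Beau Bounds}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\sm}{\smallsetminus}
\newcommand{\di}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Primitive a priori bounds]
{A priori bounds for\\ infinitely renormalizable quadratics:\\
{\small decorations and all other primitive types}}
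\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kahn and Lyubich established \emph{a priori} bounds for infinitely
renormalizable quadratic maps whose renormalization types lie in finitely many
decorations of the Mandelbrot set. We give a short proof that relies only on
classical conformal and hyperbolic geometry and treats all periods at once.
The only consequence of the decoration condition that it uses is disjointness
of the little Julia sets. It therefore gives one absolute bound for all
primitive renormalizations of all quadratic polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Take a satellite copy of the Mandelbrot set $M$ growing out of the main
cardioid, and delete one of its tips from $M$. The resulting components that
miss the cardioid are called \emph{decorations}. An infinitely renormalizable
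quadratic polynomial, or quadratic-like map, satisfies the \emph{decoration
condition} if finitely many decorations contain all the maximal little copies
of $M$ that describe its successive renormalizations. It has \emph{a priori
bounds} if these renormalizations admit representatives $R^nf:U_n\to V_n$ with
$\inf_n\mod(V_n\sm\overline U_n)>0$.

We give a new proof of the following result of Kahn and Lyubich \cite{KL2}.

\begin{mainthm}
For an infinitely renormalizable quadratic map, the decoration condition
implies a priori bounds.
\end{mainthm}

As explained in \cite{KL2}, the results of \cite{L} then give local
connectivity of the Julia sets of these polynomials, and of $M$ at their
parameters.

A renormalization is \emph{primitive} if its little Julia sets are pairwise
disjoint. Under the decoration condition, every $R^nf$ is a primitive
renormalization of $f$. So the Main Theorem, together with its refinement to
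beau bounds, will follow from one statement about a single renormalization.

\begin{thm}\label{primitive}
There is an absolute constant $\eps>0$ with the following property. Suppose
that a quadratic-like map $f:U\to V$ has a primitive renormalization of period
$p\ge2$, not necessarily its first one, and that
$\mod(V\sm\overline U)\ge 1/p$. Then this renormalization has a representative
$f^p:U'\to V'$ with $\mod(V'\sm\overline{U'})\ge\eps$.
\end{thm}

\begin{rem}
The proof in \cite{KL2} has two halves. High periods are treated by means of
the Yoccoz puzzle, the principal nest and the pseudo-puzzle. Bounded periods
are referred to Kahn's theorem \cite{K}, which rests on weighted arc diagrams
and Hubbard trees. The argument also needs pseudo-quadratic-like maps, the
Quasi-Additivity Law and Covering Lemma of \cite{KL1}, and an induction over
renormalization levels. None of these is used below. (Another approach to
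bounded periods, through degenerate limits, is announced in \cite{F}.)
\end{rem}

\begin{rem}
Bounds were later obtained for primitive types staying away from the main
molecule \cite{KL3}, for certain primitive types approaching the cusp
\cite{KL4,KKL}, and for all bounded types \cite{DL}. The remaining primitive
types are listed as open in \cite{KKL}; see also \cite{D}.
Theorem~\ref{primitive} gives bounds for them too, though we make no claim
about local connectivity of $M$ in that generality. The theorem fails for
satellite renormalizations \cite{BLOT}.
\end{rem}

The paper is organized as follows.

In \S\ref{setup} we shrink the range $V$ until the harmonic flux at the little
Julia sets is about to reach $1$. The flow lines, called \emph{legs}, will do
the job usually done by external rays.

In \S\ref{collars} we surround the little Julia sets by disjoint geodesic
collars, all of width comparable to one number $w$. The task is to bound $w$.
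We also find a rectangle of width at least $w/48$ attached to a little Julia
set.

In \S\ref{covering} a hyperbolic area count shows that the leaves of this
rectangle which exit $f^{-11p}(V)$ have total width $O(1+\sqrt w)$.

In \S\ref{moduli} we show that the other leaves have total width at most
$\max(110,w/100)$, since they are cut many times by preimages of the little
Julia sets. Thus $w/48\le w/100+O(1+\sqrt w)$, and $w$ is bounded.

\subsection{Terminology and Notation}
A \emph{disk} is a simply connected proper subdomain of $\C$. Hyperbolic
metrics have curvature $-1$. Paths are parametrized by open intervals. A path
\emph{joins} $A$ to $B$ if its distance to $A$ tends to $0$ at one end and its
distance to $B$ tends to $0$ at the other. For a compact subset $K$ of a disk
$V$, we write $\WW(V,K)$ for the extremal width of the family of paths in
$V\sm K$ joining $K$ to $\di V$. If $V\sm K$ is an annulus, this is
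$1/\mod(V\sm K)$. The standard rules for extremal width are recalled in the
Appendix as (W1)--(W5).

\subsection{Acknowledgement of sources}
The plan of locating the degeneration in wide rectangles, protecting them by
buffers, and playing the leaves that escape against those that get cut is
Kahn's \cite{K}. The geodesics around the little Julia sets and the
comparability of their lengths come from McMullen \cite{McM1}.
Lemma~\ref{span} expresses the familiar absence of periodic arcs in the
primitive case (compare \cite{K,DL}). Lemma~\ref{wide} is a weak form of the
uniform thin-thick decomposition of \cite{KL4}, proved here with the spine of
\cite{BE}. Lemma~\ref{ql} is an explicit version of a known fact
\cite{McM2,K}. Spiders are borrowed from \cite{HS}.

The closest precedent for \S\ref{covering} is Drach's recent proof of the
Covering Lemma by hyperbolic area and Dirichlet energy \cite{Dr}, where an
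extension to the Quasi-Additivity Law is also suggested. The area cost of
punctures (Lemma~\ref{punctures}) appears in the work of Ye \cite{Y}. Two
further steps make our constants independent of the period: we share the area
among all $p$ collars, and we build spiders from the legs of \S\ref{setup}
instead of aligning rectangles with a Hubbard tree.

\section{Little Julia sets, islands, and legs}\label{setup}

\subsection{Islands}
Let $f:U\to V$ be as in Theorem~\ref{primitive}, with critical point $0$. Thus
$f^p$ has a quadratic-like restriction with connected filled Julia set
$K_0\ni0$, and the \emph{little Julia sets} $K_j=f^j(K_0)$, $j\in\Z/p\Z$, are
pairwise disjoint. A \emph{representative} of the renormalization is any
quadratic-like restriction of $f^p$ with filled Julia set $K_0$. Each $K_j$ is
a full non-degenerate continuum and is a component of $f^{-1}(K_{j+1})$. The
degree $d_j$ of $f$ near $K_j$ is $2$ for $j=0$ and $1$ otherwise. Put
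\[
 \KK=\bigcup_j K_j,\qquad V^m=f^{-m}(V),\qquad \KK^m=f^{-m}(\KK),\qquad
 S^m=V^m\sm\KK^m,\qquad S=S^0 .
\]
The critical orbit lies in $\KK$, so the $V^m$ are nested disks and
$f^m:S^m\to S$ is an unbranched covering.

The components of $\KK^m$ are called \emph{islands of depth $m$}. Since $\KK$
is open and closed in $\KK^1$, an island of depth $m$ is also an island of
every greater depth.

\subsection{Choice of the range}
Let $h_n$ be the harmonic function on $V^n\sm\KK$ with boundary values $0$ on
$\KK$ and $1$ on $\di V^n$. Let $\phi_j(n)>0$ be its flux across a loop
surrounding $K_j$ alone. By (W4), $\sum_j\phi_j(n)=\WW(V^n,\KK)$.

\begin{lem}\label{stop}
There is $n\ge0$ such that $\WW(V^n,\KK)\le p$ and $\phi_j(n+p)\ge1$ for
all $j$.
\end{lem}

\begin{proof}
By the Maximum Principle, $h_{n+1}\ge h_n$ on $V^{n+1}\sm\KK$ and
$h_{n+1}\ge h_n\circ f$ on $V^{n+1}\sm\KK^1$. All three functions vanish on
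$K_j$, so their fluxes around $K_j$ are ordered in the same way:
\begin{equation}\label{flux}
 \phi_j(n+1)\ge\phi_j(n),\qquad \phi_j(n+1)\ge d_j\,\phi_{j+1}(n).
\end{equation}
In particular, $\phi_j(n+p)\ge2\phi_j(n)$. So there is a least $n\ge0$ such
that $\phi_i(n+1)\ge1$ for some $i$. By \eqref{flux},
$\phi_{i-t}(n+p)\ge\phi_{i-t}(n+1+t)\ge1$ for $0\le t\le p-1$. If $n>0$, then
all $\phi_j(n)$ are less than $1$, and their sum is less than $p$. If $n=0$,
then $\WW(V,\KK)\le1/\mod(V\sm\overline U)\le p$.
\end{proof}

Replace $f$ by its restriction $V^{n+1}\to V^n$. We will not need the
hypothesis on $\mod(V\sm\overline U)$ again. In its place, \emph{we assume
until the end of the proof of Theorem~\ref{primitive} that}
\begin{equation}\label{norm}
 \WW(V,\KK)\le p\qquad\text{and}\qquad \phi_j(p)\ge1\quad\text{for all }j.
\end{equation}

\subsection{Legs}
The domain $V^p\sm\KK$ is conformally equivalent to one with analytic
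boundary, so $h_p$ has finitely many critical points. After we discard
finitely many gradient lines of $h_p$, each of the others joins some $K_j$ to
$\di V^p$. Call these lines \emph{legs of depth $0$}. They fill finitely many
disjoint domains, which $h_p$ and its conjugate identify with rectangles
$(0,a)\times(0,1)$, the legs being the vertical segments.

These domains lift univalently under $f^m$. The lifted lines are the
\emph{legs of depth $m$}. Such a leg avoids $\KK^m\supset\KK$ and joins an
island of depth $m$ to $\di V^{m+p}$. The \emph{mass} of a measurable family
of legs of depth $m$ is the total length of the corresponding subsets of the
bases $(0,a)$. By (W3), it equals the extremal width of the family. Applying
$f^m$ to a family does not increase its mass. By \eqref{norm},
\begin{equation}\label{mass}
 \text{\emph{the legs of depth $m$ issuing from any island of depth $m$ have
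 mass at least $1$.}}
\end{equation}

\section{Geodesic collars and wide rectangles}\label{collars}

\subsection{Collars}
The hyperbolic surface $S$ consists of a compact convex core and $p+1$
funnels, cut off by disjoint simple closed geodesics. Let $D_j\supset K_j$ be
the disk bounded by the geodesic around $K_j$, and let $\ell_j$ be the length
of this geodesic. The covering of $S$ associated with $\di D_j$ is the cylinder
\[
 C_j=\{t+iy:\ t\in\R/\ell_j\Z,\ 0<y<\pi\}.
\]
Its lower half $\{y<\pi/2\}$ projects conformally onto the \emph{collar}
$D_j\sm K_j$. Its vertical lines are the geodesics perpendicular to $\di D_j$,
and $t$ is arc length along $\di D_j$. Put
\[
 w_j=\WW(D_j,K_j)=2\ell_j/\pi,\qquad w=w_0 .
\]

For an island $G$ of depth $m$ with $f^m(G)=K_j$, let $D^m(G)$ be the
component of $f^{-m}(D_j)$ containing $G$. The critical values of $f^m$ lie in
$\KK$. Hence the disks $D^m(G)$ of a given depth are pairwise disjoint, and
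$f^m:D^m(G)\sm G\to D_j\sm K_j$ is a covering of annuli. Its degree is
$2^\nu$, where $\nu$ counts the times $i\in[0,m)$ with $f^i(G)=K_0$. Thus
\begin{equation}\label{lifted}
 \WW(D^m(G),G)=2^\nu w_j .
\end{equation}

\begin{lem}\label{nest}
For all $j$ and $m$ we have:
\begin{enumerate}
\item[(i)] $h_0<1/2$ on $D_j\sm K_j$;
\item[(ii)] $D^m(K_j)\subset D_j$;
\item[(iii)] $w/2\le w_j\le w$.
\end{enumerate}
\end{lem}

\begin{proof}
On a cylinder of height $\pi$, a harmonic function that is at most $\pi$ and
tends to $0$ at the bottom is bounded above by the height function. Applied to
the lift of $\pi h_0$ to $C_j$, this gives (i).

The curve $\di D^m(K_j)$ is the geodesic around $K_j$ in $S^m$. Let $C'$ be
the associated covering cylinder of $S^m$, with height function $y'$. The
inclusion $S^m\subset S$ lifts to a holomorphic map $\iota:C'\to C_j$ which is
the identity near $K_j$ once the lower halves are identified with the collars.
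So $y\circ\iota\le y'$. Hence $\iota$ maps the lower half into the lower half,
which is (ii).

By (ii) and \eqref{lifted} with $m=1$, we have $w_j\le d_jw_{j+1}$. Therefore
$w_1\le\dots\le w_{p-1}\le w_0\le2w_1$.
\end{proof}

\begin{lem}\label{ql}
The renormalization has a representative $f^p:U'\to V'$ with
\[
 \mod(V'\sm\overline{U'})\ge \frac{e^{-4w}}{4w}.
\]
\end{lem}

\begin{proof}
Let $u$ be harmonic on $D_0\sm K_0$, equal to $0$ on $K_0$ and to $1$ on
$\di D_0$. The annulus $A=D^p(K_0)\sm K_0$ lies in $D_0$. It is a flat cylinder
of height $1$ and circumference $2w$, with height function $u'=u\circ f^p$.
By the Maximum Principle, $v=u'-u\ge0$ on $A$. The function $v$ vanishes at the
bottom and has flux $2w-w=w$, so its mean over the circle $\{u'=1/2\}$ is
$1/4$. Harnack's inequality in disks of radius $1/2$ gives
$|\nabla\log v|\le4$ on this circle. Hence $v\ge c:=e^{-4w}/4$ there.

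Let $U'=K_0\cup\{u'<1/2\}$ and $V'=K_0\cup\{u<1/2\}$. Then $f^p:U'\to V'$ is
proper of degree $2$, and $u\le1/2-c$ on $\overline{U'}$. So
$V'\sm\overline{U'}$ contains the annulus $\{1/2-c<u<1/2\}$, of modulus $c/w$.
Finally, $K_0$ is a full non-degenerate continuum completely invariant under
this quadratic-like map, so it is the filled Julia set.
\end{proof}

\subsection{The span of a path}
In the universal covering of $S$ the funnels lift to hyperbolic
\emph{half-planes}. Any two of them lie at positive distance, attained along a
common perpendicular. Let $\de$ be a path in $S$ joining $K_a$ to $K_b$, where
$a=b$ is allowed. A lift of $\de$ begins in one half-plane and ends in another,
possibly the same. Their distance is denoted $\spn\de$. We call $\de$
\emph{essential} if $\spn\de>0$.

\begin{lem}\label{span}
\leavevmode
\begin{enumerate}
\item[(i)] If a path $\de\subset S^m$ joins two distinct islands of depth $m$,
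then $f^m\de$ is essential.
\item[(ii)] If a path $\de\subset S^p$ joins $K_a$ to $K_b$ and $f^p\de$ is
essential, then $\spn\de<\spn f^p\de$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q':\D\to S^m$ be a universal covering. Then $q=f^m\circ q'$ is a
universal covering of $S$, and a $q'$-lift $\tilde\de$ of $\de$ is a $q$-lift
of $f^m\de$. Let $H$ and $H'$ be the half-planes containing its two ends. They
are mapped by $q'$ onto the annuli $D^m(G)\sm G$ and $D^m(G')\sm G'$, where $G$
and $G'$ are the islands joined by $\de$. If $G\ne G'$, then $H\ne H'$. This
proves (i).

For (ii), take $m=p$ and lift the inclusion $S^p\subset S$ to $\iota:\D\to\D$,
so that $q\circ\iota=q'$. Then $\iota\tilde\de$ is a $q$-lift of $\de$. By
Lemma~\ref{nest}(ii), the half-planes at its ends contain $\iota(H)$ and
$\iota(H')$. Since $S^p\ne S$, the map $\iota$ is not onto, and by the Schwarz
Lemma it strictly decreases distances. Apply this to the endpoints of the
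common perpendicular of $H$ and $H'$.
\end{proof}

\subsection{A wide rectangle}
A \emph{rectangle of width $x$} is a proper embedding
$[0,x]\times(0,1)\to S$ that is conformal in the interior. We identify it with
its image. Its \emph{leaves} are the images of the vertical segments. They all
join the same pair of ends of $S$.

\begin{lem}\label{wide}
There is a rectangle of width at least $w/48$ whose leaves either join some
$K_a$ to $\di V$, or are essential paths joining some $K_a$ to some $K_b$.
\end{lem}

\begin{proof}
Consider the half-planes over all $p+1$ funnels. They form a locally finite
family. The \emph{cell} of a half-plane $H$ is the set of points at least as
close to $H$ as to any other half-plane. The points equidistant from two
half-planes form a geodesic, and reflection in it exchanges the two. So the
cells are convex polygons. As the core of $S$ is compact, their boundaries
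project to a finite graph $T\subset S$, with vertices of valence at least $3$,
and every geodesic perpendicular to $\di H$ leaves the cell of $H$. Thus
$S\sm T$ is foliated by perpendicular rays, each running from $T$ out through a
funnel. In particular, $S$ deformation retracts to $T$. Hence $\chi(T)=1-p$,
and $T$ has at most $3(p-1)$ edges.

The rays issuing from one side of an edge cross an arc of a boundary geodesic.
There are at most $6(p-1)$ such arcs, and they cover the boundary geodesics up
to finitely many points. By Lemma~\ref{nest}(iii), $\sum\ell_j\ge\pi pw/4$. So
the interior of some edge contains a closed segment $e$ whose rays on one side
cross an arc of some $\di D_a$ of length $s=\pi w/24$.

Let $\Pi$ be the union of the rays issuing from both sides of $e$. It is a
properly embedded strip, and it lifts to a quadrilateral whose ends lie in two
distinct half-planes. It remains to estimate the width of this quadrilateral.
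In the coordinates of the covering cylinders, each half of $\Pi$ has the form
$\{0\le t\le s,\ 0<y\le\psi(t)\}$ with $\psi<\pi$. By the reflection symmetry,
the parameters $t$ of the two halves can be chosen to agree along $e$. Suppose
a conformal metric $\rho$ gives length at least $1$ to each curve
$\{t=\mathrm{const}\}$ of $\Pi$. By the Cauchy--Schwarz inequality,
$\int\rho^2\,dy\ge1/(2\pi)$ along each of them, so
$\area_\rho\Pi\ge s/(2\pi)=w/48$. Uniformizing $\Pi$ gives the required
rectangle.
\end{proof}

\section{Hyperbolic area and a covering estimate}\label{covering}

The following estimate takes over the roles of both the Covering Lemma and the
Quasi-Additivity Law. Its constants do not depend on $p$, although the degree
of $f^{11p}$ does.

\begin{prop}\label{escape}
For every $a$ we have $\WW(V^{11p},K_a)\le 9+2^{18}\sqrt w$.
\end{prop}

\begin{proof}
Let $P=\{f^i(0):1\le i\le12p\}\subset\KK$. Let $\lambda$ and $\sigma$ be the
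hyperbolic metrics of $V$ and $V\sm P$. Extend $h_0$ by $0$ over $\KK$ and put
$u=\min(1,\max(0,3-4h_0))$. This function has compact support in $V$. It equals
$1$ on all the collars by Lemma~\ref{nest}(i). By (W4) and \eqref{norm}, its
Dirichlet integral is $4\WW(V,\KK)\le4p$. Lemma~\ref{hardy} now bounds the
total $\lambda$-area of the collars by $16p$, and Lemma~\ref{punctures} gives
\[
 \sum_j\area_\sigma(D_j\sm K_j)\le16p+24\pi p<100p .
\]
So some collar $D_j\sm K_j$ has $\sigma$-area less than $100$. By (W5), it
contains a Jordan curve $\eta$ around $K_j$ of $\sigma$-length at most
$10\sqrt w$.

Choose $m\in[11p,12p)$ with $a+m\equiv j$ modulo $p$. The preimage $\eta'$ of
$\eta$ in $D^m(K_a)$ is a Jordan curve around $K_a$, and it covers $\eta$ with
degree at most $2^{12}$. Since $P$ contains the critical values of $f^m$, the
map $f^m:V^m\sm f^{-m}(P)\to V\sm P$ is a local hyperbolic isometry. Its domain
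lies in $V^{11p}$. By the Schwarz Lemma, the length of $\eta'$ in the
hyperbolic metric of the disk $V^{11p}$ is at most $L=10\cdot2^{12}\sqrt w$.

Cover $\eta'$ by at most $L/2+1$ closed hyperbolic balls of radius $1$ in
$V^{11p}$. For each such ball $B$,
\[
 \WW(V^{11p},B)=\frac{2\pi}{\log\coth(1/2)}<9 .
\]
Every path from $K_a$ to $\di V^{11p}$ meets one of the balls. By (W1) and
(W2), we get $\WW(V^{11p},K_a)\le9(L/2+1)\le9+2^{18}\sqrt w$.
\end{proof}

\section{Bounding the moduli}\label{moduli}

It remains to deal with the leaves that do not escape.

\begin{prop}\label{stay}
A rectangle $\Pi\subset V^{11p}$ with essential leaves has width
$x\le\max(110,\,w/100)$.
\end{prop}

The proof occupies the next three subsections, in which we assume that $x>110$.
Divide $\Pi$ along leaves into five rectangles $\Pi_1,\dots,\Pi_5$ of width
$x/5$, numbered from left to right.

\subsection{Few legs enter the rectangle}

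\begin{lem}\label{few}
For each $m\le10p$, the legs of depth $m$ that meet $\Pi_2\cup\Pi_3\cup\Pi_4$
have mass at most $10/x<1/11$.
\end{lem}

\begin{proof}
The set $\Pi\cup\KK$ is compact and lies in $V^{11p}\subset V^{m+p}$. A leg of
depth $m$ tends to $\di V^{m+p}$, so it eventually leaves this set. Since it
avoids $\KK$, it can leave $\Pi$ only through a vertical side. Hence each leg
in question crosses $\Pi_1$ or $\Pi_5$ from one vertical side to the other.
Each of these two families of crossings has width $5/x$, and (W1) and (W2)
apply.
\end{proof}

Call an island of depth $10p$ \emph{new} if it is not an island of depth $9p$.

\begin{lem}\label{reach}
A new island $G$ that meets $\Pi_3$ meets every leaf of $\Pi_2$ or every leaf
of $\Pi_4$.
\end{lem}

\begin{proof}
Suppose $G$ misses a leaf of $\Pi_2$ and a leaf of $\Pi_4$. Being connected and
disjoint from $\KK$, it lies in the open rectangle between them. Then all legs
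of depth $10p$ issuing from $G$ meet that rectangle. By \eqref{mass}, this
contradicts Lemma~\ref{few}.
\end{proof}

\subsection{Leaves are cut many times}

\begin{lem}\label{cut}
Every leaf $\gamma$ of $\Pi_3$ contains $2^{10}$ disjoint open arcs, each
joining a point of $\gamma$ that lies on a new island to an island of depth
$9p$.
\end{lem}

\begin{proof}
Let $m$ range over the eleven values $0,p,\dots,10p$. A leg of depth $0$ that
meets $f^m\gamma$ is the image of a leg of depth $m$ that meets $\gamma$. By
Lemma~\ref{few}, the legs of depth $0$ meeting at least one of the curves
$f^m\gamma$ have mass less than $1$. So by \eqref{mass} we can choose, for each
$j$, one leg of depth $0$ issuing from $K_j$ that misses all these curves. Let
$\Sigma$ be the union of the $p$ chosen legs (a \emph{spider}), and let
\[
 \Delta=V^p\sm(\KK\cup\Sigma).
\]

The legs are disjoint and connect each hole of $V^p\sm\KK$ to the outer
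boundary, so $\Delta$ is a disk. Fix a lift of $\Delta$ to the universal
covering of $S$. For small $t>0$, the component of $\{0<h_p<t\}$ around $K_j$
is an annulus in $D_j$, which $\Sigma$ cuts along a single gradient line. Its
intersection with $\Delta$ is therefore connected, and lifts into a single
half-plane $H_j$. Consequently,
\begin{equation}\label{same}
 \text{\emph{every path in $\Delta$ joining $K_a$ to $K_b$ has span
 $\dist(H_a,H_b)$.}}
\end{equation}

Call an open arc of $\gamma$ a \emph{link of depth $m$} if it lies in $S^m$ and
joins two distinct islands of depth $m$. The leaf $\gamma$ is essential and
lies in $\Delta$. By \eqref{same} it joins distinct little Julia sets, so it is
a link of depth $0$.

We claim that each link $\de$ of depth $m\le9p$ meets $\KK^{m+p}$. If not,
$\de$ is also a link of depth $m+p$. Then the paths $f^m\de\subset S^p$ and
$f^{m+p}\de$ both lie in $\Delta$. They join the same little Julia sets, since
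$f^p$ maps each $K_j$ to itself. By \eqref{same}, their spans are equal. But
the second path is essential by Lemma~\ref{span}(i), so the first has smaller
span by Lemma~\ref{span}(ii). This proves the claim.

Thus $\de$ meets $\KK^{m+p}\sm\KK^m$, a compact set disjoint from the islands
at the ends of $\de$. The part of $\de$ before its first point in this set and
the part after its last point in this set are two disjoint links of depth
$m+p$. Each joins a point of $\gamma\cap(\KK^{m+p}\sm\KK^m)$ to an island of
depth $m$. Starting from $\gamma$ and doubling ten times, we obtain the
required arcs.
\end{proof}

\subsection{Counting the islands}

\begin{proof}[Proof of Proposition~\ref{stay}]
Let $G_1,\dots,G_N$ be the new islands that meet $\Pi_3$. By Lemma~\ref{cut},
$N\ge1$. The orbit of a new island is disjoint from $\KK$ up to time $9p$, so
it visits $K_0$ at most once before time $10p$. By \eqref{lifted} and
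Lemma~\ref{nest}(iii), each of the disjoint annuli $D^{10p}(G_i)\sm G_i$ has
width at most $2w$. Give each of them the flat metric of height $1$, and extend
by zero to a conformal metric $\rho$. Its total area is at most $2wN$.

By Lemma~\ref{reach}, one of the rectangles $\Pi_2$, $\Pi_4$ has the property
that each of its leaves meets at least $N/2$ of the $G_i$. A leaf that meets
$G_i$ crosses the surrounding annulus on the way in and on the way out. So
these leaves have $\rho$-length at least $N$. Each arc in Lemma~\ref{cut}
crosses one of the annuli, so the leaves of $\Pi_3$ have $\rho$-length at least
$2^{10}$. By (W3),
\[
 \frac x5\,N^2\le2wN\qquad\text{and}\qquad\frac x5\,2^{20}\le2wN .
\]
The first inequality gives $N\le10w/x$. The second then gives
$2^{20}x^2\le100w^2$, so $x<w/100$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{primitive}]
Take the rectangle of Lemma~\ref{wide}, attached to $K_a$. A leaf that is not
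contained in $V^{11p}$ has an initial arc joining $K_a$ to $\di V^{11p}$. By
Proposition~\ref{escape}, (W1) and (W3), these leaves have total width at most
$9+2^{18}\sqrt w$.

The remaining leaves, if any, are essential, and they form an interval. Indeed,
the open rectangle between two of them is a bounded domain whose boundary lies
in the union of these two leaves and $\KK$, hence in $V^{11p}$. As $V^{11p}$ is
simply connected, it contains this domain. Applying Proposition~\ref{stay} to
closed subintervals, we see that the interval has length at most
$\max(110,w/100)$. Altogether,
\[
 \frac w{48}\le\frac w{100}+119+2^{18}\sqrt w .
\]
If $w\ge1$, this implies $w/100\le2^{19}\sqrt w$. So in all cases
$w\le2^{52}$, and Lemma~\ref{ql} provides the required representative.
\end{proof}

We can now state the Main Theorem in its refined form, in which the bounds are
eventually independent of the map.

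\begin{beau}
Let $f:U\to V$ be a quadratic-like map with $\mod(V\sm\overline U)\ge\de>0$.
Suppose that $f$ is $n$ times renormalizable, where
$n\ge\max(1,\log_2(1/\de))$, and that each of the $n$ successive
renormalizations is primitive. This holds in particular if their types lie in
decorations. Then $R^nf$ has a representative $U_n\to V_n$ with
$\mod(V_n\sm\overline U_n)\ge\eps$, where $\eps$ is the constant of
Theorem~\ref{primitive}.
\end{beau}

\begin{proof}
The only maximal copies of $M$ that are not primitive are the satellites of the
main cardioid, and none of them lies in a decoration. This justifies the
assertion about decorations.

A primitive renormalization of a primitive renormalization is again primitive.
To see this, let $K_j$, $j\in\Z/p\Z$, be the little Julia sets of the first
one. Second-level little Julia sets lying in different $K_j$ are disjoint, and
so are those lying in $K_0$. For $0<j<p$, those lying in $K_j$ are carried to
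those in $K_0$ by the homeomorphism $f^{p-j}:K_j\to K_0$, so they are disjoint
as well.

Hence $R^nf$ is a primitive renormalization of $f$, and its period is at least
$2^n\ge1/\de$. Theorem~\ref{primitive} applies.
\end{proof}

For an infinitely renormalizable map satisfying the decoration condition, this
covers all but finitely many levels, and each of those has some representative
of positive modulus. The Main Theorem follows. A quadratic polynomial has a
quadratic-like restriction with $\de=1$, so for polynomials the bound $\eps$
holds on every level.

\section{Appendix: Extremal width and hyperbolic area}

\subsection{Extremal width}
The \emph{extremal width} of a path family is the infimum of the areas of the
conformal metrics in which all its paths have length at least $1$. We use the
following classical facts; see \cite{A}.

\begin{enumerate}
\item[(W1)] If every path of one family contains a path of another, then the
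width of the first is at most that of the second.
\item[(W2)] The width of a union of families is at most the sum of their
widths.
\item[(W3)] In disjoint Euclidean rectangles of height $1$, the vertical
segments over a set of total measure $\mu$ form a family of width $\mu$. So if
they all have $\rho$-length at least $L$, then $\rho$ has area at least
$\mu L^2$.
\item[(W4)] Let $K$ be a finite union of disjoint full non-degenerate continua
in a disk $V$. Let $h$ be harmonic on $V\sm K$, equal to $0$ on $K$ and to $1$
on $\di V$. Then $\WW(V,K)$ is the total flux of $h$, and the Dirichlet
integral of $h$ over $\{s<h<t\}$ is $(t-s)\WW(V,K)$ for $0\le s<t\le1$.
\item[(W5)] An annulus of modulus $1/w$ carrying a conformal metric of area $A$
contains a Jordan curve of length at most $\sqrt{wA}$ that separates its two
ends.
\end{enumerate}

\subsection{Two area estimates}
Let $\lambda$ be the hyperbolic metric of a disk $V$.

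\begin{lem}\label{hardy}
If $u$ is a Lipschitz function with compact support in $V$, then
$\int u^2\lambda^2\le4\int|\nabla u|^2$.
\end{lem}

\begin{proof}
Both sides are conformally invariant, so let $V$ be the upper half-plane, with
$\lambda=1/y$. On each vertical line, integration by parts and the
Cauchy--Schwarz inequality give
\[
 \int\frac{u^2}{y^2}\,dy=2\int\frac{u\,u_y}{y}\,dy
 \le2\Big(\int\frac{u^2}{y^2}\,dy\Big)^{1/2}\Big(\int u_y^2\,dy\Big)^{1/2}.
\]
This is Hardy's inequality $\int u^2y^{-2}\,dy\le4\int u_y^2\,dy$. Integrate it
over all vertical lines.
\end{proof}

\begin{lem}\label{punctures}
Let $P\subset V$ be finite, and let $\sigma$ be the hyperbolic metric of
$V\sm P$. Then $\area_\sigma E\le\area_\lambda E+2\pi|P|$ for every measurable
$E\subset V\sm P$.
\end{lem}

\begin{proof}
We may take $V=\D$ and $P\subset\{|z|<r_0\}$ with $r_0<1$. By the Schwarz
Lemma, $\sigma\ge\lambda$, and on the annulus $\{r_0<|z|<1\}$ the metric
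$\sigma$ is at most the hyperbolic metric of that annulus. The ratio of the
latter to $\lambda$ tends to $1$ as $|z|\to1$. So the mean $g(r)$ of
$\log(\sigma/\lambda)$ over $\{|z|=r\}$ is non-negative and tends to $0$ as
$r\to1$. Hence $g'(r_k)\le0$ along some sequence $r_k\to1$.

For $r>r_0$, apply the Gauss--Bonnet formula to both metrics on $\{|z|<r\}$,
where $\sigma$ has $|P|$ cusps, and subtract:
\[
 \int_{|z|<r}(\sigma^2-\lambda^2)=2\pi|P|+2\pi r\,g'(r).
\]
Letting $r=r_k\to1$, we get $\int_V(\sigma^2-\lambda^2)\le2\pi|P|$. The
integrand is non-negative, so the same bound holds for the integral over $E$.
\end{proof}

\end{document}
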